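\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{lemA}{Lemma A}

\newcommand{\inner}[2]{\langle#1,#2\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ad}{Ad}

\usepackage{hyperref}

\title[Oriented Zoll families in rank two]{Oriented Zoll families of minimal spheres and the failure of the Bott--Samelson theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct oriented Zoll families of embedded minimal hyperspheres in symmetric spaces of rank two, including $\S^2\times\S^2$, all complex quadrics of higher dimension, $SU(3)$ and $Sp(2)$. In other words, these spaces contain a smooth family of minimal spheres with exactly one member tangent to each cooriented hyperplane. The previously known examples of such families of embedded hypersurfaces live on the manifolds underlying the compact rank one symmetric spaces.

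It follows that the Bott--Samelson theorem has no counterpart for oriented Zoll families of minimal hypersurfaces, in dimensions five and seven and in every even dimension $n\geq 4$. We also show that a closed manifold with such a family of embedded hypersurfaces is simply connected, so that four is the first dimension in which the failure can occur.

The construction is equivariant. It reduces the problem to finding a strictly convex solution of a singular differential equation in a maximal flat.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric is called \textit{Zoll} when its geodesics are simple closed curves of a common length. The compact rank one symmetric spaces (CROSSes) are the basic examples, and spheres carry many others \cite{Zoll,Gui}. The topology, on the other hand, is very constrained. By the Bott--Samelson theorem, a manifold with a Zoll metric has the integral cohomology ring of a CROSS (\cite{Bes}, Theorem 7.23).

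L. Ambrozio, F. Marques and A. Neves \cite{AMN1} introduced an analogue in minimal hypersurface theory. A \textit{Zoll family} is a smooth family of closed embedded minimal hypersurfaces with exactly one member tangent to each tangent hyperplane of the ambient manifold. They deformed the round sphere through metrics with Zoll families, and they characterized such metrics on $\S^3$ by the equality of the spherical area widths \cite{AMN2}. Families of this kind are also the hypothesis of the uniqueness theorem of J. G\'alvez and P. Mira \cite{GM}. Recently, G. Martins \cite{Mar} showed that only spheres and real projective spaces carry Zoll families (see also C. Lange \cite{Lan}).

This excludes the remaining CROSSes, although their minimal distance spheres behave in a very similar way. To include them, D. Guajardo \cite{Gua} proposed to keep track of orientations. We use his notion in the following form. Let $M$ be a connected Riemannian manifold of dimension $n\geq3$, with unit tangent bundle $SM$. A cooriented hypersurface lifts to $SM$ by means of its unit normal. An \textit{oriented Zoll family of minimal hypersurfaces} is a family $\{\Sigma_\sigma\}_{\sigma\in P}$ of closed, connected, cooriented, immersed minimal hypersurfaces such that:
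\begin{itemize}
\item[$a)$] every unit vector of $M$ is the normal of exactly one $\Sigma_\sigma$, at exactly one point; and
\item[$b)$] the resulting map $SM\rightarrow P$ is a smooth fiber bundle.
\end{itemize}
(In \cite{Gua}, the lifts are only required to form a foliation, so that our examples also satisfy that definition.)

Every simply connected CROSS has such a family \cite{Gua}, and so do the spheres of \cite{AMN1}. As far as we know, no other closed manifold was known to carry one with embedded members. If minimality is dropped, there is no restriction at all, because small distance spheres satisfy $a)$ and $b)$ in every closed manifold (\cite{Lan}, Section 2.2). The same happens for curves: small circles exist on every closed surface, and it is the geodesic equation that restricts the topology. These results leave open the Bott--Samelson problem for the oriented theory:
\begin{center}
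\textit{Must a closed manifold with an oriented Zoll family of embedded\\ minimal hypersurfaces have the cohomology of a CROSS?}
\end{center}

We show that the answer is no, even for Einstein metrics.

\begin{thm}\label{thmA}
Let $M$ be one of the following symmetric spaces:
\begin{itemize}
\item[$i)$] an Einstein product $\S^p\times\S^q$ of round spheres, with $p,q\geq2$ and $p+q\leq7$;
\item[$ii)$] a complex quadric $Q_k=SO(k+2)/(SO(2)\times SO(k))$, $k\geq3$, or the group $Sp(2)$;
\item[$iii)$] $SU(3)/SO(3)$, $SU(3)$, $SU(6)/Sp(3)$ or $E_6/F_4$.
\end{itemize}
Then $M$ contains an embedded minimal hypersphere whose translates by the identity component of the isometry group form an oriented Zoll family, parametrized by $M$.
\end{thm}

\begin{cor}\label{corB}
Let $n=5$, $n=7$, or let $n\geq4$ be even. There is a closed simply connected Einstein manifold of dimension $n$ that has an oriented Zoll family of embedded minimal spheres, and whose integral cohomology ring is not that of a CROSS.
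\end{cor}

In particular, these manifolds admit no Zoll metric, and no metric with a Zoll family in the unoriented sense. Minimality nevertheless does restrict the topology, and the bound $n\geq4$ is optimal.

\begin{thm}\label{thmC}
Let $M$ be a closed manifold of dimension $n\geq3$ with an oriented Zoll family of embedded minimal hypersurfaces. Then any two members of the family intersect, and $M$ is simply connected. If $n=3$, then $M$ is diffeomorphic to $\S^3$.
\end{thm}

Embeddedness is essential here. Families of immersed spheres exist on lens spaces (see \cite{Lan}), and our examples give fundamental groups that do not act freely on any sphere, such as $\Z_k\times\Z_k$.

\begin{cor}\label{corD}
Every finite subgroup of $SU(3)$ is the fundamental group of a closed Einstein $8$-manifold with an oriented Zoll family of immersed minimal spheres.
\end{cor}

The spheres of Theorem \ref{thmA} are invariant under an isotropy group. By the reduction of W.-Y. Hsiang and H. B. Lawson \cite{HL}, they correspond to curves in a maximal flat. This reduction has long been used to produce minimal hyperspheres in spaces of rank two, including spaces of our list, by W.-T. Hsiang and W.-Y. Hsiang \cite{HH1,HH2}, by these authors and P. Tomter \cite{HHT}, and by C. Gorodski \cite{Gor1,Gor2}. Shooting from the walls of the chamber, and the use of oscillations around a minimal cone, come from that line of work (see also \cite{Ale}). We do not claim that each individual sphere below is new. Our contribution consists of two points. The translates of an invariant hypersphere satisfy $a)$ and $b)$ as soon as its profile in the flat is \textit{strictly convex}, and in the spaces listed above the shooting can be carried out within the class of strictly convex curves.

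We do not know whether Corollary \ref{corB} holds for odd $n\geq9$, whether there are examples of rank at least three, or whether the bound $p+q\leq7$ is necessary.

\subsection{Plan of the paper}
Section \ref{secprelim} recalls the facts about symmetric spaces that we need. In Section \ref{secconstruction}, we show that convex profiles generate families satisfying $a)$ and $b)$, and we set up the shooting method. Section \ref{seccases} treats the three root systems in turn, and proves Theorem \ref{thmA} and its corollaries. Theorem \ref{thmC} is proved in Section \ref{sectopology}. The Appendix deals with the singular initial value problem at a wall.

\section{Preliminaries and notations}\label{secprelim}

Let $M=G/K$ be a simply connected symmetric space of compact type, where $G$ is the identity component of the isometry group. Write $\mathfrak{g}=\mathfrak{k}\oplus\fp$, identify $\fp$ with the tangent space at $o=eK$, and set $\Exp X=\exp(X)o$. Fix a maximal abelian subspace $\fa\subset\fp$, with Weyl group $W$. We have an orthogonal decomposition
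\begin{equation}\label{eqdecomp}
\fp=\fa\oplus\bigoplus_{\alpha}\fp_\alpha,\qquad m_\alpha=\dim\fp_\alpha,
\end{equation}
indexed by the positive restricted roots. These are linear forms on $\fa$, normalized so that the Jacobi operator of $H\in\fa$ acts on $\fp_\alpha$ as $\alpha(H)^2$. The \textit{walls} are the hyperplanes on which some root takes a constant value in $\pi\Z$. The \textit{alcove} is the set where $0<\alpha<\pi$ for all positive roots. We put
\begin{equation*}
\Omega=\{H\in\fa\,|\,|\alpha(H)|<\pi\text{ for all }\alpha\},\qquad \delta=\prod_\alpha|\sin\alpha|^{m_\alpha},\qquad L=\log\delta.
\end{equation*}
The following facts are classical. For the first one, and for the root multiplicities quoted later, see \cite{Hel}.
\begin{itemize}
\item[(S1)] Every $K$-orbit in $\fp$ meets $\fa$. For each $Y\in\fp_\alpha$ there is $Z\in\mathfrak{k}$ with $[Z,H]=\alpha(H)Y$ for all $H\in\fa$. The map $(\exp H)_*^{-1}\circ d\Exp_H$ is the identity on $\fa$, and multiplication by $\sin\alpha(H)/\alpha(H)$ on $\fp_\alpha$.
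\item[(S2)] The cut locus of $o$ is its first conjugate locus \cite{Cri}. Hence $\Exp$ embeds $\Ad(K)\Omega$ into $M$.
\item[(S3)] Every smooth $W$-invariant function on $\fa$ extends to a smooth $K$-invariant function on $\fp$ \cite{Dad}.
\item[(S4)] Let $\Gamma\subset\Omega$ be a $W$-invariant hypersurface with unit normal $\nu$ and mean curvature $\mathrm{div}_\Gamma\,\nu$. Away from the walls, the mean curvature of $\Exp(\Ad(K)\Gamma)$ is $\mathrm{div}_\Gamma\,\nu+\inner{\nabla L}{\nu}$ \cite{HL}.
\end{itemize}

Suppose now that $\fa$ is a plane, and consider a point that lies on exactly one wall. Choose orthonormal coordinates $(u,v)$ in which the wall is $\{v=0\}$. Near that point,
\begin{equation}\label{eqwall}
L=\mu\log|v|+E(u,v),
\end{equation}
where $\mu>0$ is the multiplicity of the wall, and $E$ is real analytic and even in $v$.

\section{Construction}\label{secconstruction}

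\subsection{From convex bodies to Zoll families}
The first step works in any rank.

\begin{prop}\label{propconvex}
Let $C\subset\Omega$ be a compact $W$-invariant convex body whose boundary is smooth and has positive principal curvatures. Then $\Sigma=\Exp(\Ad(K)\partial C)$ is an embedded hypersphere. The lifts of its translates $g\Sigma$, cooriented outwards, are the fibers of a smooth $G$-equivariant fiber bundle $SM\rightarrow M$.
\end{prop}

\begin{proof}
Let $h$ be the support function of $C$. It is $W$-invariant, homogeneous of degree one, and smooth away from zero, and $D^2h(v)$ is positive definite on $v^\perp\subset\fa$. Applying (S3) to the product of $h$ with a radial cut-off function, we extend $h$ to a $K$-invariant homogeneous function $\hat h$, smooth on $\fp\setminus\{0\}$. Put $X=\nabla\hat h$. This map is $K$-equivariant, and it agrees with $\nabla h$ on $\fa$.

Let $v\in\fa$ be a unit vector on which no root vanishes. Differentiating the identity $X(\Ad(k)v)=\Ad(k)\nabla h(v)$ and using (S1), we see that $D^2\hat h(v)$ preserves \eqref{eqdecomp}. It equals $D^2h(v)$ on $\fa$, and on $\fp_\alpha$ it is multiplication by
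\begin{equation*}
\rho_\alpha(v)=\frac{\alpha(\nabla h(v))}{\alpha(v)}.
\end{equation*}
By continuity, the same description holds at every unit vector of $\fa$. Let $s_\alpha$ be the reflection in $\ker\alpha$, and $e$ a unit normal to $\ker\alpha$. If $\alpha(v)\neq0$, strict convexity gives
\begin{equation*}
0<\inner{\nabla h(v)-\nabla h(s_\alpha v)}{v-s_\alpha v}=4|\alpha|^{-2}\alpha(\nabla h(v))\,\alpha(v).
\end{equation*}
If $\alpha(v)=0$, the limiting value of $\rho_\alpha$ is $D^2h(v)(e,e)$, which is positive because $e\perp v$. Thus $\rho_\alpha>0$ in both cases, and $D^2\hat h(v)$ is positive definite on $v^\perp\subset\fp$.

By invariance, this holds for all $v$ in the unit sphere $S\fp$. Therefore $\hat h$ is the support function of a smooth, positively curved convex body in $\fp$, and $X:S\fp\rightarrow\Ad(K)\partial C$ is the inverse of the Gauss map of its boundary. By (S2), $\Sigma$ is an embedded sphere.

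We claim that the outward normal of $\Sigma$ at $\Exp X(v)$ is $(\exp X(v))_*v$. By equivariance, we may assume that $v\in\fa$. Then $X(v)\in\fa$, and the map $(\exp X(v))_*^{-1}\circ d\Exp_{X(v)}$ fixes $v$ and preserves $v^\perp$, by (S1). The claim follows.

Finally, identify $SM$ with $G\times_KS\fp$ and define
\begin{equation*}
\Phi:SM\rightarrow SM,\qquad\Phi[g,v]=[g\exp X(v),v].
\end{equation*}
This map is well defined because $X$ is $K$-equivariant, and it commutes with $G$. It is a diffeomorphism, with inverse $[g,v]\mapsto[g\exp(-X(v)),v]$. By the claim, it sends the unit sphere at $go$ onto the lift of $g\Sigma$. The composition of $\Phi^{-1}$ with the base point projection is the required bundle.
\end{proof}

\subsection{The profile equation}
From now on $M$ has rank two. We use orthonormal coordinates $(x,y)$ on $\fa$ such that the alcove has a side on the positive $x$-axis and lies above it. For a unit speed curve $\gamma(s)$, we write its tangent, normal and curvature as
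\begin{equation*}
\tau=(-\sin\varphi,\cos\varphi),\qquad\nu=(\cos\varphi,\sin\varphi),\qquad\kappa=\varphi',
\end{equation*}
so that $\nu'=\kappa\tau$. By (S4), the minimal surface equation becomes
\begin{equation}\label{eqprofile}
\kappa=-\inner{\nabla L}{\nu}=-\sum_\alpha m_\alpha\,\alpha(\nu)\cot\alpha(\gamma).
\end{equation}
Differentiating, we find $\kappa'=-D^2L(\tau,\nu)-\kappa\inner{\nabla L}{\tau}$, that is,
\begin{equation}\label{eqfirst}
(\delta\kappa)'=-\delta B,\qquad B:=D^2L(\tau,\nu)=-\sum_\alpha m_\alpha\,\alpha(\tau)\alpha(\nu)\csc^2\alpha(\gamma).
\end{equation}
In particular, $\kappa'=-B$ at the zeros of $\kappa$. One more derivative shows that, wherever $\kappa=\kappa'=0$,
\begin{equation}\label{eqsecond}
\kappa''=-D^3L(\tau,\tau,\nu)=-2\sum_\alpha m_\alpha\,\alpha(\tau)^2\alpha(\nu)\cot\alpha(\gamma)\csc^2\alpha(\gamma).
\end{equation}

By Lemma A of the Appendix, exactly one solution of \eqref{eqprofile} leaves a wall orthogonally at a given point as in \eqref{eqwall}. It depends analytically on the point, it extends analytically by reflection, and its curvature on the wall is
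\begin{equation}\label{eqwallcurv}
\kappa=-\frac{\inner{\nabla E}{\nu}}{1+\mu}.
\end{equation}
We denote by $\gamma_r$ the solution that starts at $(r,0)$ with $\varphi(0)=0$.

Call a solution a \textit{convex profile} if it lies in $\Omega$, runs through the Weyl chamber from one of its walls to the other, meets both orthogonally, has $\kappa>0$ up to and including its endpoints, and has total curvature equal to the angle of the chamber. The $W$-translates of a convex profile form a smooth closed curve of positive curvature whose normal turns once. This curve bounds a $W$-invariant convex body, contained in the convex set $\Omega$. By (S4), the sphere of Proposition \ref{propconvex} is minimal on a dense set, and hence everywhere. Thus, \textit{to prove Theorem \ref{thmA}, it is enough to find a convex profile in each of the listed spaces.}

\subsection{Shooting among convex arcs}
In each case we shall choose an open polygon $T$ inside the alcove with a side on the $x$-axis, an angle $\omega\in(0,\pi/2]$, and an open interval $I$. For $r\in I$, the point $(r,0)$ will be interior to that side, and $\gamma_r$ will have $\kappa(0)>0$. Let $(0,s_r)$ be the maximal interval on which
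\begin{equation*}
\gamma_r\in T,\qquad\kappa>0,\qquad\varphi<\omega.
\end{equation*}
We call this piece the \textit{convex part} of $\gamma_r$. On it, $x$ decreases while $y$ and $\varphi$ increase. Hence $s_r<\infty$, and the limits
\begin{equation*}
P_r=\lim_{s\to s_r}\gamma_r(s)\in\overline{T},\qquad\varphi_r=\lim_{s\to s_r}\varphi(s)\in(0,\omega]
\end{equation*}
exist, with $y(P_r)>0$ and $x(P_r)<r$. If $P_r\in T$, then $\kappa(s_r)=0$ or $\varphi_r=\omega$. Consider the disjoint sets
\begin{equation*}
\cI=\{r\in I\,|\,\varphi_r<\omega\},\qquad\cJ=\{r\in I\,|\,\varphi_r=\omega,\ P_r\in T\}.
\end{equation*}

\begin{lem}\label{lemshooting}
\begin{itemize}
\item[$i)$] If $r\in\cJ$ and $\kappa(s_r)>0$, then $r$ is an interior point of $\cJ$.
\item[$ii)$] Let $r\in\overline{I}$. Suppose that $\gamma_r$ is defined on $[0,\bar s]$ and lies in the alcove for $s>0$, that $|\varphi|<\omega$ on $[0,\bar s]$, and that $\kappa(\bar s)<0$ or $\gamma_r(\bar s)\notin\overline{T}$. Then all points of $I$ close to $r$ belong to $\cI$.
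\item[$iii)$] If $P_r$ lies on exactly one wall, then the convex part meets that wall orthogonally.
\item[$iv)$] If $\cI$ and $\cJ$ are open and $\emptyset\neq\cI\neq I$, then $\varphi_r=\omega$ and $P_r\in\partial T$ for some $r\in I$.
\end{itemize}
\end{lem}

\begin{proof}
Items $i)$ and $ii)$ follow from the continuous dependence of $\gamma_r$ on $r$ in the $C^2$ topology. For $iii)$, use the coordinates of \eqref{eqwall}. Along the convex part, $|v|\leq s_r-s$. If the limit of $\nu$ were not parallel to the wall, \eqref{eqprofile} would give $|\kappa|\geq c/(s_r-s)$ near $s_r$, for some $c>0$. This is impossible, since $\int\kappa\,ds=\varphi_r$. For $iv)$, take a boundary point of $\cI$ in $I$. It belongs neither to $\cI$ nor to $\cJ$.
\end{proof}

In the situation of item $iii)$, the uniqueness in Lemma A shows that the arc is analytic up to $P_r$ and satisfies \eqref{eqwallcurv} there.

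\subsection{The model at a right angle}
The next lemma is the only place where small multiplicities are needed.

\begin{lem}\label{lemcone}
Let $(r_1,0)$ be a vertex of the alcove that lies on exactly two walls, $\{x=r_1\}$ and $\{y=0\}$, with multiplicities $a$ and $b$. Assume that $a+b\leq5$, and put $\varphi_*=\arctan\sqrt{a/b}$. For every $r<r_1$ close enough to $r_1$, there are $0<s_1<s_2$ such that $\gamma_r((0,s_2])$ lies in the alcove, and
\begin{equation*}
|\varphi|<\pi/2\text{ on }[0,s_2],\qquad\kappa>0\text{ on }[0,s_1],\qquad\varphi(s_1)>\varphi_*,\qquad\kappa(s_2)<0.
\end{equation*}
\end{lem}

\begin{proof}
Put $\varepsilon=r_1-r$, $x=r_1-\varepsilon X$ and $y=\varepsilon Y$. Up to a constant, $L$ is the sum of $a\log X+b\log Y$ and a function that is analytic in $(X,Y,\varepsilon)$, even in $Y$, and zero for $\varepsilon=0$. By Lemma A, the rescaled curves converge in $C^2$, on compact intervals, to the solution of
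\begin{equation*}
X'=\sin\varphi,\qquad Y'=\cos\varphi,\qquad\varphi'=\kappa=\frac{a\cos\varphi}{X}-\frac{b\sin\varphi}{Y}
\end{equation*}
that starts at $(1,0)$ with $\varphi=0$. The conclusions are open conditions, so it suffices to verify them for this solution.

We have $\kappa(0)=a/(1+b)>0$. As long as $\kappa\geq0$, we have $\varphi<\pi/2$, and $X$ and $Y$ increase. Let $(R,\theta)$ be polar coordinates in the $(X,Y)$-plane, and let $dt=ds/R$. Then
\begin{equation*}
\frac{d\theta}{dt}=\cos(\theta+\varphi),\qquad\frac{d\varphi}{dt}=\frac{a\cos\varphi}{\cos\theta}-\frac{b\sin\varphi}{\sin\theta}.
\end{equation*}
This system has the equilibrium $(\theta,\varphi)=(\pi/2-\varphi_*,\varphi_*)$. With $N=a+b$, the characteristic polynomial of its linearization is $z^2+(N+1)z+2N$. The discriminant $N^2-6N+1$ is negative for $2\leq N\leq5$, so the equilibrium is a focus.

Suppose that $\kappa>0$ for all $s$. Then $\varphi$ increases to a limit $\varphi_\infty$, the angle $\theta$ tends to $\pi/2-\varphi_\infty$, and $s\kappa\rightarrow a\cot\varphi_\infty-b\tan\varphi_\infty$. Since $\kappa$ is integrable, $\varphi_\infty=\varphi_*$. As $R\leq1+s$, the time $t$ tends to infinity. We obtain a nonconstant orbit that converges to a focus with $\varphi$ monotone, which is impossible.

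Hence $\kappa$ has a first zero $s_0$. There, $\tan\theta=(b/a)\tan\varphi$ and
\begin{equation*}
0\geq\kappa'=\sin\varphi\cos\varphi\left(\frac{b}{Y^2}-\frac{a}{X^2}\right).
\end{equation*}
Thus $\tan^2\theta\geq b/a$, or equivalently $\varphi(s_0)\geq\varphi_*$. Equality would place the orbit at the equilibrium. Therefore $\varphi(s_0)>\varphi_*$ and $\kappa'(s_0)<0$. Take $s_1$ slightly smaller and $s_2$ slightly larger than $s_0$.
\end{proof}

\section{Convex profiles in rank two}\label{seccases}

Equation \eqref{eqprofile} is unaffected by a rescaling of the metric, so we normalize the roots as convenient.

\subsection{Products of spheres}
Put $a=p-1$, $b=q-1$ and $\lambda=\sqrt{a/b}$. The product of a $p$-sphere of radius $\lambda$ with the unit $q$-sphere is Einstein. Its positive roots are $u:=x/\lambda$ and $y$, with multiplicities $a$ and $b$. Equations \eqref{eqprofile} and \eqref{eqfirst} read
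\begin{align}
\kappa&=-b\,(\lambda\cos\varphi\cot u+\sin\varphi\cot y),\label{eqprod1}\\
(\delta\kappa)'&=b\,\delta\sin\varphi\cos\varphi\,(\csc^2y-\csc^2u).\label{eqprod2}
\end{align}
The lines $\{u=\pi/2\}$, $\{y=\pi/2\}$ and $\{u+y=\pi\}$ are solutions, and the equation is invariant under the reflection through the center $u=y=\pi/2$. We choose
\begin{equation*}
T=\{0<u<\pi,\ 0<y<\pi\},\qquad\omega=\pi/2,\qquad I=(\lambda\pi/2,\lambda\pi).
\end{equation*}
For $r\in I$, \eqref{eqwallcurv} gives $\kappa(0)>0$.

\subsubsection{Endpoints on the boundary}\label{sssboundary}
Suppose that $P_r\in\partial T$. We claim that the convex part is then a convex profile, and in particular that $r\notin\cI$.

We first exclude the vertex $u=0$, $y=\pi$. Let $z=-du/dy=\lambda^{-1}\tan\varphi$, an increasing function on the convex part. By \eqref{eqprod1},
\begin{equation*}
\frac{d\varphi}{dy}=b\lambda\,(z\cot(\pi-y)-\cot u).
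\end{equation*}
Assume that the arc ends at this vertex. If $z<1$ throughout, then $u<\pi-y$, and the right-hand side is negative near the end, a contradiction. Otherwise $z\geq z_0>1$ near the end, so that $u\geq\pi-y$ there. The right-hand side is then at least $b\lambda(z_0-1)\cot(\pi-y)$, which is not integrable. This is again a contradiction.

Since $\varphi_r>0$, Lemma \ref{lemshooting} $iii)$ excludes the rest of the side $\{y=\pi\}$. Thus $P_r$ is an interior point of the side $\{u=0\}$, and $\varphi_r=\pi/2$. By \eqref{eqwallcurv}, $0\leq\kappa(s_r)=-b\cot y/(1+a)$. If this number were zero, uniqueness would force $\gamma_r$ to be the line $\{y=\pi/2\}$. Hence $\kappa(s_r)>0$, and the claim is proved.

\subsubsection{The sets $\cI$ and $\cJ$ are open}
If $r\in\cJ$, then $0\leq\kappa(s_r)=-b\cot y$, and equality would again force $\gamma_r$ to be the line $\{y=\pi/2\}$. So Lemma \ref{lemshooting} $i)$ applies.

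If $r\in\cI$, then $P_r\in T$, $\kappa(s_r)=0$ and $\kappa'(s_r)\leq0$. By Lemma \ref{lemshooting} $ii)$, it suffices to show that $\kappa<0$ just after $s_r$. This is clear if $\kappa'(s_r)<0$. Otherwise, \eqref{eqprod2} gives $u=y$ or $u+y=\pi$ at $P_r$. Suppose that $P_r$ is not the center. Then \eqref{eqprod1} excludes $u=y$, and for $u+y=\pi$ it gives $\tan\varphi_r=\lambda$. This would make $\gamma_r$ the line $\{u+y=\pi\}$, which it is not. Therefore $P_r$ is the center. By uniqueness, $\gamma_r$ is symmetric about it, and $\kappa(s_r+t)=-\kappa(s_r-t)<0$ for small $t>0$.

\subsubsection{The set $\cI$ is nonempty and proper}
Since $a+b\leq5$, Lemma \ref{lemcone} and Lemma \ref{lemshooting} $ii)$ show that $r\in\cI$ when $r$ is close to $\lambda\pi$.

Now let $r=\lambda(\pi/2+\varepsilon)$, with $\varepsilon>0$ small. Fix $\eta\in(0,\pi/8)$, to be chosen later independently of $\varepsilon$. Over $0\leq y\leq\pi-\eta$, the curve $\gamma_r$ is a graph $u=U(y)$ that solves
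\begin{equation*}
\frac{U''}{1+\lambda^2U'^2}=b\,(\cot U-U'\cot y).
\end{equation*}
Hence $U=\pi/2+\varepsilon w+O(\varepsilon^2)$ in $C^2$, where
\begin{equation*}
w''+b\cot y\,w'+bw=0,\qquad w(0)=1,\qquad w'(0)=0.
\end{equation*}
The function $V=\sin^by\,(w'\cos y+w\sin y)$ satisfies
\begin{equation*}
V'=w\sin^by\cos y,\qquad\left(\frac{w}{\cos y}\right)'=\frac{V}{\sin^by\cos^2y}.
\end{equation*}
As $V(0)=0$, it follows that $w>\cos y$ on $(0,\pi/2)$, and that $w(\pi/2)=V(\pi/2)>0$. Thus $w''(\pi/2)<0$. Since $\kappa=-\lambda U''\cos^3\varphi$, we have $\kappa>0$ on a fixed neighborhood of $y=\pi/2$, for all small $\varepsilon$. On the rest of $(0,\pi-\eta]$, we have $\sin y<\sin U$ for small $\varepsilon$.

Suppose that $r\in\cI$. At $P_r$ we have $\kappa=0$ and, by \eqref{eqprod2}, $\sin u\leq\sin y$. By the previous paragraph, $y(P_r)>\pi-\eta$, and therefore $u(P_r)<\eta$. So the convex part travels from $u=3\pi/8$ to $u=\pi/8$ inside the strip $\{y>\pi-\eta\}$. By the time it reaches $u=\pi/4$, it has $\tan\varphi\geq\lambda\pi/(8\eta)$, which exceeds $1$ for small $\eta$. From there to $u=\pi/8$, along a length of at least $\lambda\pi/8$, equation \eqref{eqprod1} gives
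\begin{equation*}
\kappa\geq b\left(\frac{\cot\eta}{\sqrt2}-\lambda\cot\frac{\pi}{8}\right).
\end{equation*}
If $\eta$ was chosen small enough, this contradicts $\varphi<\pi/2$. Hence $\cI\neq I$.

Lemma \ref{lemshooting} $iv)$ and \S\ref{sssboundary} now give a convex profile.

\subsection{Complex quadrics and $Sp(2)$}
The positive roots are $x$ and $y$, each with multiplicity $a$, together with
\begin{equation*}
\xi=\frac{x+y}{2},\qquad\zeta=\frac{x-y}{2},
\end{equation*}
each with multiplicity $m$. Here $(a,m)=(1,k-2)$ for $Q_k$, and $(a,m)=(2,2)$ for $Sp(2)$. We let $T$ be the alcove $\{0<y<x<\pi\}$, and $\omega=\pi/4$. Equations \eqref{eqprofile} and \eqref{eqfirst} become
\begin{align}
-\kappa={}&a\,(\cos\varphi\cot x+\sin\varphi\cot y)\nonumber\\
&+\frac m2\big((\cos\varphi+\sin\varphi)\cot\xi+(\cos\varphi-\sin\varphi)\cot\zeta\big),\label{eqquad1}\\
B={}&\frac a2\sin2\varphi\,(\csc^2x-\csc^2y)+\frac m4\cos2\varphi\,(\csc^2\zeta-\csc^2\xi).\label{eqquad2}
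\end{align}
The line $\ell=\{x+y=\pi\}$ is a solution, with $\varphi\equiv\pi/4$. By \eqref{eqwallcurv}, the initial curvature of $\gamma_r$ is
\begin{equation*}
\kappa(0)=-\frac{a\cot r+m\cot(r/2)}{1+a}.
\end{equation*}
This is an increasing function of $r\in(0,\pi)$, with a unique zero $r_0$. We take $I=(r_0,\pi)$.

The key fact is that convexity can only be lost transversally.

\begin{lem}\label{lemdouble}
If a solution has $\kappa=\kappa'=0$ at a point of $T$ where $0<\varphi<\pi/4$, then $\kappa''<0$ at that point.
\end{lem}

\begin{proof}
In $T$ we have $0<\zeta<\xi<\pi-\zeta$, so the second term of \eqref{eqquad2} is positive. Since $B=0$, we obtain $\sin x>\sin y$, and hence $x+y<\pi$. It follows that $y$, $\xi$ and $\zeta$ are less than $\pi/2$, and that $|\cot x|\csc^2x<\cot y\csc^2y$. All positive roots are positive on $\nu$. Therefore the terms of $\xi$ and $\zeta$ in the sum of \eqref{eqsecond} are nonnegative. The terms of $x$ and $y$ add up to
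\begin{equation*}
a\sin\varphi\cos\varphi\,\big(\sin\varphi\cot x\csc^2x+\cos\varphi\cot y\csc^2y\big),
\end{equation*}
which is positive because $\sin\varphi<\cos\varphi$.
\end{proof}

\subsubsection{Endpoints on the boundary}\label{sssquad}
Suppose that $P_r\in\partial T$. Since $y(P_r)>0$ and $x(P_r)<\pi$, it is a point $(x,x)$ with $0<x<\pi$. By Lemma \ref{lemshooting} $iii)$, $\varphi_r=\pi/4$. By \eqref{eqwallcurv},
\begin{equation*}
0\leq\kappa(s_r)=-\frac{(2a+m)\cot x}{\sqrt2\,(1+m)}.
\end{equation*}
If $x=\pi/2$, uniqueness would give $\gamma_r\subset\ell$. Thus $\kappa(s_r)>0$, and the convex part is a convex profile.

\subsubsection{The sets $\cI$ and $\cJ$ are open}
If $r\in\cI$, then $P_r\in T$ and $\kappa(s_r)=0$. As $\kappa>0$ before $s_r$, Lemma \ref{lemdouble} gives $\kappa'(s_r)<0$, and Lemma \ref{lemshooting} $ii)$ applies. If $r\in\cJ$, then \eqref{eqquad1} gives
\begin{equation*}
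-\sqrt2\,\kappa(s_r)=a\,\frac{\sin(x+y)}{\sin x\sin y}+m\cot\xi.
\end{equation*}
Both terms have the sign of $\pi-x-y$. So $\kappa(s_r)=0$ would imply that $\gamma_r$ is tangent to $\ell$, and hence contained in it. Therefore $\kappa(s_r)>0$, and Lemma \ref{lemshooting} $i)$ applies.

\subsubsection{The set $\cI$ is nonempty and proper}
The curvature of $\gamma_{r_0}$ is an even function of $s$ that vanishes at zero. Write $\kappa=cs^2+O(s^4)$, so that $\varphi=cs^3/3+O(s^5)$. We have $\delta=\delta_0s^a(1+O(s^2))$ with $\delta_0>0$, and \eqref{eqquad2} gives
\begin{equation*}
B=\left(-\frac{ac}{3}+\frac m2\cot\frac{r_0}{2}\csc^2\frac{r_0}{2}\right)s+O(s^3).
\end{equation*}
Comparing the leading terms in $(\delta\kappa)'=-\delta B$, we find
\begin{equation*}
\left(2+\frac{2a}{3}\right)c=-\frac m2\cot\frac{r_0}{2}\csc^2\frac{r_0}{2}<0.
\end{equation*}
Thus $\gamma_{r_0}$ has negative curvature for small $s>0$. By Lemma \ref{lemshooting} $ii)$, every $r>r_0$ close to $r_0$ belongs to $\cI$.

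At the vertex $(\pi,0)$, both walls have multiplicity $a\leq2$. Lemma \ref{lemcone} applies with $\varphi_*=\pi/4$, and shows that every $r$ close to $\pi$ belongs to $\cJ$.

Lemma \ref{lemshooting} $iv)$ and \S\ref{sssquad} now give a convex profile.

\subsection{Spaces of type $A_2$}
For the four spaces in item $iii)$ of Theorem \ref{thmA}, all roots have the same multiplicity $m$, equal to $1$, $2$, $4$ and $8$ respectively. The alcove is the equilateral triangle on which the affine functions
\begin{equation*}
\alpha_1=\frac{\sqrt3x-y}{2},\qquad\alpha_2=y,\qquad\alpha_3=\pi-\alpha_1-\alpha_2
\end{equation*}
are positive, and $L=m\sum_i\log\sin\alpha_i$. The function $L$ is invariant under all symmetries of this triangle, so its medians are solutions. Put $c_i=\cot\alpha_i$, $\nu_i=d\alpha_i(\nu)$ and $\tau_i=d\alpha_i(\tau)$. Explicitly,
\begin{align*}
(\nu_1,\nu_2,\nu_3)&=\big(\cos(\varphi+\pi/6),\ \sin\varphi,\ -\cos(\varphi-\pi/6)\big),\\
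(\tau_1,\tau_2,\tau_3)&=\big(-\sin(\varphi+\pi/6),\ \cos\varphi,\ \sin(\varphi-\pi/6)\big).
\end{align*}
These two vectors and $(1,1,1)$ form an orthogonal basis of $\R^3$. A direct computation gives
\begin{equation}\label{eqsums}
\sum_i\nu_i\tau_i^2=\frac34\sin3\varphi,\qquad\sum_i\nu_i\tau_i^3=0.
\end{equation}
The profile equation is $\kappa=-m\sum_i\nu_ic_i$. We work in one half of the alcove, and choose
\begin{equation*}
T=\{0<\alpha_2<\alpha_1,\ \alpha_3>0\},\qquad\omega=\pi/6,\qquad I=\big(\pi/\sqrt3,\,2\pi/\sqrt3\big).
\end{equation*}
For $r\in I$, we have $\kappa(0)=-\sqrt3\,m\cot(\sqrt3r/2)/(1+m)>0$. By Lemma \ref{lemshooting} $iii)$, $P_r$ is never on the wall $\{\alpha_3=0\}$. So it lies either in $T$ or in the interior of the median $\{\alpha_1=\alpha_2\}$, and $\gamma_r$ is smooth there.

\begin{lem}\label{lemA2}
For every $r\in I$, $\kappa(s_r)>0$.
\end{lem}

\begin{proof}
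Suppose that $\kappa(s_r)=0$. At $P_r$, the vector $(c_i)$ is orthogonal to $(\nu_i)$, so that $c_i=\bar c+\rho\tau_i$ for some numbers $\bar c$ and $\rho$. The mean $\bar c$ is positive, because the $\alpha_i$ are the angles of a triangle. By \eqref{eqfirst} and \eqref{eqsums},
\begin{equation*}
\kappa'(s_r)=m\sum_i\nu_i\tau_i(1+c_i^2)=\frac32\,m\,\bar c\,\rho\sin3\varphi_r.
\end{equation*}
Since $c_2\geq c_1$ and $\tau_2>\tau_1$, we have $\rho\geq0$. Since $\kappa'(s_r)\leq0$, we conclude that $\rho=0$ and $\kappa'(s_r)=0$. But then \eqref{eqsecond} gives
\begin{equation*}
\kappa''(s_r)=-\frac32\,m\,\bar c\,(1+\bar c^2)\sin3\varphi_r<0.
\end{equation*}
This contradicts the positivity of $\kappa$ before $s_r$.
\end{proof}

By this lemma, $\cJ$ is open, and $P_r$ lies on the median whenever $r\in\cI$. The curve crosses the median transversally, because $\tau_1<\tau_2$. By Lemma \ref{lemshooting} $ii)$, $\cI$ is open too. The solution $\gamma_{\pi/\sqrt3}$ is the vertical median, and it leaves $\overline T$ with $\varphi\equiv0$. The same item shows that $\cI\neq\emptyset$.

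Next, let $r$ be close to $2\pi/\sqrt3$, so that $\varepsilon=\alpha_3(r,0)<\pi/4$ is small. On the convex part, $\tau_3\leq0$, and hence $\alpha_3\leq\varepsilon$. Suppose that $P_r$ is on the median. Then $\alpha_2(P_r)>3\pi/8$, so the convex part contains an arc of length at least $\pi/8$ on which $\pi/4\leq\alpha_2\leq3\pi/8$. On this arc, $|c_1|\leq1$ and $|c_2|\leq1$, so that
\begin{equation*}
\kappa\geq m\left(\frac{\sqrt3}{2}\cot\varepsilon-2\right).
\end{equation*}
For small $\varepsilon$, this contradicts $\varphi<\pi/6$. Hence $\cI\neq I$.

By Lemma \ref{lemshooting} $iv)$, there is $r\in I$ such that $P_r$ is on the median and $\varphi_r=\pi/6$. This means that the convex part meets the median orthogonally. By uniqueness, $\gamma_r$ continues as its own mirror image, and reaches the wall $\{\alpha_1=0\}$ orthogonally with $\varphi=\pi/3$. By Lemma \ref{lemA2}, its curvature is positive throughout. It is therefore a convex profile.

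\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thmA}]
We have found a convex profile in each case. Proposition \ref{propconvex} and (S4) give the required family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
For $n=4$, $5$ and $7$, take $\S^2\times\S^2$, $\S^2\times\S^3$ and $\S^3\times\S^4$. Their rational cohomology rings are not generated by one element, as that of a CROSS is. For $n=2k\geq6$, take $Q_k$. Its second cohomology group is infinite cyclic, so the only CROSS that could have the same ring is $\mathbb{CP}^k$. However, the $k$-th power of a generator of $H^2(Q_k;\Z)$ is twice a generator of $H^{2k}(Q_k;\Z)$, because $Q_k$ is a hypersurface of degree two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
A finite subgroup $F\subset SU(3)$ acts freely on $M=SU(3)$ by left translations. The bundle $SM\rightarrow M$ of Proposition \ref{propconvex} is $F$-equivariant, so it descends to a bundle $S(F\backslash M)\rightarrow F\backslash M$. Its fibers are the lifts of the immersed minimal spheres obtained by projecting the translates of $\Sigma$.
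\end{proof}

\section{Topology of embedded families}\label{sectopology}

Let $\Pi:SM\rightarrow P$ be the bundle of an oriented Zoll family, and let $z$ be the unit normal of $\Sigma_\sigma$ at a point. The canonical contact form of $SM$ vanishes on the fibers of $\Pi$. Its value at $z$ therefore descends to a nonzero covector $\beta_z\in T^*_\sigma P$. The number $\beta_z(w)$ is the normal velocity of the hypersurface, at that point, when $\sigma$ moves in the direction $w$. We use a standard property of Legendrian fibrations with closed connected fibers (see \cite{Lan}, Section 2.2): for $n\geq3$, the map $z\mapsto\R_{>0}\beta_z$ is a diffeomorphism from $\Sigma_\sigma$ onto the sphere of rays in $T^*_\sigma P$. In particular, every member of the family is a sphere.

\begin{proof}[Proof of Theorem \ref{thmC}]
We first prove that any two members meet, without using the compactness of $M$.

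Fix $\sigma$, and choose coordinates on $P$ centered at $\sigma$. The member with small coordinate $w$ is the normal graph over $\Sigma_\sigma$ of a function of the form $\beta_z(w)+O(|w|^2)$. By the property above, the maximum of $\beta_z(w)$ over $z$ is at least $c|w|$, and its minimum is at most $-c|w|$, for some $c>0$. Hence \textit{all members close to a given one intersect it}.

Suppose that $\Sigma_{\sigma_0}\cap\Sigma_{\sigma_1}=\emptyset$, and join $\sigma_0$ to $\sigma_1$ by a path $\sigma_t$ in the connected manifold $P$. Let $t_0>0$ be the first time at which $\Sigma_{\sigma_t}$ meets $\Sigma_{\sigma_1}$. Near each common point, $\Sigma_{\sigma_{t_0}}$ lies on one side of $\Sigma_{\sigma_1}$, since otherwise the two would have met earlier. By the strong maximum principle and connectedness, they coincide as sets. But $\Sigma_{\sigma_t}$ meets $\Sigma_{\sigma_{t_0}}$ for all $t$ close to $t_0$. This contradicts the choice of $t_0$.

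Now let $\widetilde M$ be the universal cover of $M$. The fibers of $\Pi$ are simply connected. Hence the lifts of the members to $\widetilde M$ form an oriented Zoll family of embedded minimal spheres, parametrized by a covering of $P$. If $M$ were not simply connected, two different lifts of the same embedded sphere would be disjoint members of this family, which we have just excluded. For $n=3$, the last assertion follows from Perelman's solution of the Poincar\'e conjecture (see \cite{MT}).
\end{proof}

\section*{Appendix}

We prove the statement about solutions that meet a wall orthogonally. Results of this kind go back to \cite{HH2}. We include the proof because we need uniqueness among $C^1$ curves, and dependence on a parameter.

In the coordinates of \eqref{eqwall}, consider a graph $u=f(v)$, $v\geq0$, with normal $\nu=(1,-f')/\sqrt{1+f'^2}$. Put $w=f'/\sqrt{1+f'^2}$, so that $\kappa=-w'$. Equation \eqref{eqprofile} is equivalent to
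\begin{equation}\label{eqEL}
\big(v^\mu e^Ew\big)'=\frac{v^\mu e^EE_u}{\sqrt{1-w^2}},
\end{equation}
where $E$ and $E_u$ are evaluated at $(f(v),v)$.

\begin{lemA}
Let $\mu>0$, and let $E(u,v,\varepsilon)$ be real analytic near $(u_0,0,0)$ and even in $v$. For $(u_1,\varepsilon)$ close to $(u_0,0)$, equation \eqref{eqEL} has a solution near $v=0$ with $f(0)=u_1$ and $f'(0)=0$. It is even in $v$, jointly analytic in $(v,u_1,\varepsilon)$, and satisfies
\begin{equation*}
f''(0)=\frac{E_u(u_1,0,\varepsilon)}{1+\mu}.
\end{equation*}
Any solution on $v>0$ that is $C^1$ up to $v=0$, with the same initial values, coincides with it near $v=0$.
\end{lemA}

\begin{proof}
For $C^1$ functions with these initial values, \eqref{eqEL} is equivalent to
\begin{equation*}
w(v)=v\,e^{-E(f(v),v,\varepsilon)}\int_0^1t^\mu\left(\frac{e^EE_u}{\sqrt{1-w^2}}\right)(tv)\,dt,
\end{equation*}
where $f(v)=u_1+\int_0^vw(1-w^2)^{-1/2}$. Consider the holomorphic functions $w(v,u_1,\varepsilon)$ on a complex polydisc of radius $\eta$ about $(0,u_0,0)$ that are odd in $v$, real for real arguments, and bounded by $1/2$. With the supremum norm, they form a complete metric space. Because of the factor $v$, the right-hand side has size $O(\eta)$ and Lipschitz constant $O(\eta)$. It also preserves parity and reality. For small $\eta$, it is therefore a contraction of this space, and its fixed point is the desired solution. Differentiating at $v=0$ gives $w'(0)=E_u/(1+\mu)$. The same Lipschitz estimate, for continuous real functions on a short interval $[0,\eta]$, gives the uniqueness.
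\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} H. Alencar, \textit{Minimal hypersurfaces of $\R^{2m}$ invariant by $SO(m)\times SO(m)$}, Trans. Amer. Math. Soc. 337 (1993), 129--141.

\bibitem{AMN1} L. Ambrozio, F. C. Marques and A. Neves, \textit{Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}, arXiv:2112.01448.

\bibitem{AMN2} L. Ambrozio, F. C. Marques and A. Neves, \textit{Rigidity theorems for the area widths of Riemannian manifolds}, arXiv:2408.14375.

\bibitem{Bes} A. L. Besse, \textit{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{Cri} R. Crittenden, \textit{Minimum and conjugate points in symmetric spaces}, Canad. J. Math. 14 (1962), 320--328.

\bibitem{Dad} J. Dadok, \textit{On the $C^\infty$ Chevalley's theorem}, Adv. Math. 44 (1982), 121--131.

\bibitem{GM} J. A. G\'alvez and P. Mira, \textit{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. 116 (2020), 459--480.

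\bibitem{Gor1} C. Gorodski, \textit{Closed minimal hypersurfaces in compact symmetric spaces}, Internat. J. Math. 3 (1992), 629--651.

\bibitem{Gor2} C. Gorodski, \textit{Minimal hyperspheres in rank two compact symmetric spaces}, Bol. Soc. Brasil. Mat. 27 (1996), 1--22.

\bibitem{Gua} D. Guajardo, \textit{Oriented Zoll families of minimal hypersurfaces in $\mathbb{CP}^n$ and $\mathbb{HP}^n$}, arXiv:2610.25379.

\bibitem{Gui} V. Guillemin, \textit{The Radon transform on Zoll surfaces}, Adv. Math. 22 (1976), 85--119.

\bibitem{Hel} S. Helgason, \textit{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{HH1} W.-T. Hsiang and W.-Y. Hsiang, \textit{Examples of codimension-one closed minimal submanifolds in some symmetric spaces. I}, J. Differential Geom. 15 (1980), 543--551.

\bibitem{HH2} W.-T. Hsiang and W.-Y. Hsiang, \textit{On the existence of codimension-one minimal spheres in compact symmetric spaces of rank 2. II}, J. Differential Geom. 17 (1982), 583--594.

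\bibitem{HHT} W.-T. Hsiang, W.-Y. Hsiang and P. Tomter, \textit{On the existence of minimal hyperspheres in compact symmetric spaces}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 287--305.

\bibitem{HL} W.-Y. Hsiang and H. B. Lawson, \textit{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. 5 (1971), 1--38.

\bibitem{Lan} C. Lange, \textit{Rigidity and deformations of Besse families of minimal hypersurfaces}, arXiv:2610.33261.

\bibitem{Mar} G. Martins, \textit{Topological and spectral rigidity of hypersurface Zoll manifolds}, arXiv:2609.20689.

\bibitem{MT} J. Morgan and G. Tian, \textit{Ricci flow and the Poincar\'e conjecture}, American Mathematical Society, 2007.

\bibitem{Zoll} O. Zoll, \textit{\"Uber Fl\"achen mit Scharen geschlossener geod\"atischer Linien}, Math. Ann. 57 (1903), 108--133.

\end{thebibliography}

\end{document}
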